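\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\dq}{\overline{\partial}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rem}{Rem}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[$\dq$ at singular boundary points]
{About the $\dq$-equation at singular points of a strongly pseudoconvex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a pure dimensional analytic set near the closure of a strongly
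pseudoconvex domain $D$, and $\Omega=Y\cap D$. Nothing is assumed about the
singularities of $Y$ or about the way in which $Y$ meets $bD$. We solve the first
Cousin problem on $\Omega$ with sup-norm estimates, all norms being taken on $\Omega$
itself. It follows that the approximation theorem of Henkin, Kerzman and Lieb holds on
$\Omega$, that Gleason's problem is solvable, and that the $\dq$-equation for a
$(0,1)$-form has a bounded solution as soon as it has one near each point of
$\ol\Omega$. If $Y$ is normal, we give a necessary and sufficient condition for the
existence of a H\"older continuous solution. We evaluate it on products of cones with
$\C^k$, and show by an example with rational singularities that the boundary carries
obstructions of its own.
\end{abstract}

\maketitle

\section{Introduction}

The sup-norm estimates for the $\dq$-equation found by Grauert and Lieb \cite{GL} and by
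Henkin \cite{He1} are the key to the function theory of strongly pseudoconvex domains.
They solve the Cousin problem with bounded data, and they lead to the approximation
theorem of Henkin, Kerzman and Lieb and to the solution of Gleason's problem (see
\cite{HL}, \cite{Ra}). On Stein manifolds this is well understood. We ask how much of it
remains true on Stein spaces with arbitrary singularities.

For an analytic set $Y$ in $\C^N$, there are two ways to proceed.

The extrinsic way is to move the problem into $\C^N$. This works if $Y$ is smooth,
because bounded holomorphic functions then have bounded extensions (Henkin \cite{He2},
Amar \cite{Am}). For singular $Y$ they need not have such extensions (Diederich and
Mazzilli \cite{DM}), and further conditions must be imposed (see \cite{AM}, \cite{An}).
The integral formulas of Henkin and Polyakov \cite{HP} and of Andersson and Samuelsson
\cite{AS} apply to singular sets, but they do not give sup-norm estimates in general.
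Estimates for ambient norms on arbitrary homogeneous varieties are also the subject of
the recent proofs of the Arveson--Douglas conjecture \cite{BD}, \cite{DFT}, which we do
not use.

The intrinsic way is to work on the manifold $Y^*$ of regular points with the induced
metric. H\"older estimates of this kind go back to Forn{\ae}ss and Gavosto \cite{FG} and
were developed in \cite{AZ}, \cite{RZ} and \cite{ALRSW}. For the $L^2$-theory see
\cite{OV} and \cite{Ru2}. Our starting point is Ruppenthal's paper \cite{Ru1}. Its
Theorem 8.1 concerns a strongly pseudoconvex neighborhood of the vertex in the cone over a
projective manifold $X$. There, bounded $\dq$-closed $(0,1)$-forms have bounded solutions
exactly if $H^1(X,\OO(\mu))=0$ for all $\mu\geq1$.

In that theorem, and as far as we know in all intrinsic sup-norm estimates up to the
boundary, the boundary lies in $Y^*$. On a Stein space this forces the singularities in
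the domain to be isolated, since a singular set of positive dimension must reach the
boundary. The result of Forn{\ae}ss, {\O}vrelid and Vassiliadou \cite{FOV} allows
arbitrary singularities, but it asks the forms to vanish to high order on the singular
set, and its estimates hold on a smaller domain.

In this paper the singular set may meet the boundary in any way. Let
$D\subset\subset\C^N$ be a strongly pseudoconvex domain with smooth boundary and $Y$ a
reduced analytic set of pure dimension $n\geq1$ in a neighborhood of $\ol D$. Put
\[ \Omega=Y\cap D,\qquad \Omega^*=Y^*\cap D . \]
This covers the sublevel sets of strictly plurisubharmonic exhaustion functions on Stein
spaces (Section \ref{sec:stein}). Let $\wt\OO_Y$ be the sheaf of weakly holomorphic
functions, that is, of holomorphic functions on $Y^*$ which are locally bounded on $Y$.
Our main result says that the Cousin problem with bounds meets no obstruction at all.

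\begin{thm}\label{thm:cousin}
Let $\F\subset\wt\OO_Y^{\,r}$ be a coherent subsheaf, for example $\OO_Y$ or $\wt\OO_Y$,
and let $U_1,\dots,U_k$ be open sets which cover $\ol\Omega$. There is a constant $C$
such that every cocycle of bounded sections $g_{ij}\in\F(\Omega\cap U_i\cap U_j)$ can be
written as $g_{ij}=g_j-g_i$ with $g_i\in\F(\Omega\cap U_i)$ and
\[ \max_i\ \sup|g_i|\leq C\max_{i,j}\ \sup|g_{ij}| . \]
If $\F\subset\OO_Y^r$ and the $g_{ij}$ are continuous on $\ol\Omega\cap U_i\cap U_j$,
then the $g_i$ can be chosen continuous on $\ol\Omega\cap U_i$.
\end{thm}

Let $H^\infty(\Omega)$ denote the bounded functions in $\OO_Y(\Omega)$, and
$A(\Omega)=\OO_Y(\Omega)\cap C^0(\ol\Omega)$. The classical theorems on these algebras
hold without any restriction on $Y$:

\begin{thm}\label{thm:approx}
{\rm(a)} Every $g\in A(\Omega)$ is a uniform limit on $\ol\Omega$ of functions
holomorphic near $\ol D$. Every $g\in H^\infty(\Omega)$ is a pointwise limit of such
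functions $g_\nu$ with $\sup_\Omega|g_\nu|\leq C\sup_\Omega|g|$.

{\rm(b)} For $p\in\Omega$, the functions $z_1-p_1,\dots,z_N-p_N$ generate the ideal of
$p$ in $H^\infty(\Omega)$ and in $A(\Omega)$.
\end{thm}

For the $\dq$-equation we need the natural scale at the boundary. Let $\rho$ be a
defining function of $D$ and $\delta=-\rho$. For $\zeta\in D$ and $v\in\C^N$, put
\begin{equation}\label{eq:box}
|v|_\zeta^2=\frac{|v|^2}{\delta(\zeta)}+\frac{|\partial\rho(\zeta)v|^2}{\delta(\zeta)^2},
\qquad B(\zeta,\eps)=\{z:|z-\zeta|_\zeta<\eps\}.
\end{equation}
We call these sets \emph{boxes}. Equations on $\Omega^*$ are meant in the sense of
distributions, and H\"older continuity refers to the distance of $\C^N$.

\begin{thm}\label{thm:dbar}
Let $\omega$ be a $(0,1)$-form on $\Omega^*$.

{\rm(a)} The equation $\dq\eta=\omega$ has a bounded solution on $\Omega^*$ exactly if
each point of $\ol\Omega$ has a neighborhood $U$ such that it has a bounded solution on
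$\Omega^*\cap U$.

{\rm(b)} It has a bounded solution if the following condition holds:
\begin{itemize}
\item[$(*)$] there are $\eps,\gamma,C>0$ such that, for each $\zeta\in\Omega$, the
equation has a solution on $\Omega^*\cap B(\zeta,\eps)$ which is bounded by
$C\delta(\zeta)^\gamma$.
\end{itemize}

{\rm(c)} If $Y$ is normal and $\omega$ is bounded, then there is a solution which is
H\"older continuous on $\ol\Omega$ exactly if $(*)$ holds.
\end{thm}

As an application, Ruppenthal's criterion extends to singular sets of positive dimension:

\begin{thm}\label{thm:cone}
Let $Y=C_X\times\C^k$, where $C_X$ is the affine cone over a connected projective
manifold $X$. Assume that $S=\{0\}\times\C^k$ meets $D$ and is transversal to $bD$. Then
every bounded $\dq$-closed $(0,1)$-form on $\Omega^*$ has a bounded solution exactly if
$H^1(X,\OO(\mu))=0$ for all $\mu\geq1$. If so, and if $C_X$ is normal, the solution can
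be chosen H\"older continuous on $\ol\Omega$.
\end{thm}

One might expect that the obstructions at interior points always decide the question, as
they do in \cite{Ru1}. This is false, so the boundary points cannot be omitted from
Theorem \ref{thm:dbar}(a).

\begin{thm}\label{thm:example}
There are a hypersurface $Y\subset\C^8$ with rational singularities along a line and a
ball $D$ whose boundary is transversal to this line, such that the following holds. Every
bounded $\dq$-closed $(0,1)$-form on $\Omega^*$ has a bounded solution near each point of
$\Omega$, but some such form has no bounded solution on $\Omega^*$.
\end{thm}

Our strategy is as follows. When a box near the boundary is magnified to unit size, $Y$
degenerates and its sheets may collapse onto each other. A bounded holomorphic function
can take quite different values on sheets which are extremely close. This is why it may
have no bounded extension. We show in Theorem \ref{thm:gen} that the bounded sections of
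$\F$ over all boxes are nevertheless generated, with bounded coefficients, by one finite
dimensional space of global sections. The price is that this space has to be normed anew
in each box. Repeating the construction for the relations gives a complex of trivial
bundles with variable norms, on which the weighted kernels of Berndtsson and Andersson
\cite{BA} lose nothing.

Theorem \ref{thm:gen} rests on three known ideas. Our division lemma is a version for
sequences of Hironaka's local flattening \cite{HLT}, proved by the division algorithm of
Grauert \cite{Gr} and Hironaka. Dividing a series by its largest coefficient is a device
of Denef and van den Dries \cite{DD}. The use of valuations to separate collapsing sheets
is modeled on the reduced fibre theorem \cite{BLR}.

We treat only $(0,1)$-forms, and our H\"older exponents are not optimal. We do not know
how to express $(*)$ through a desingularization for general $Y$.

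The paper is organized as follows. Sections 2 to 5 contain the tools. Theorems
\ref{thm:cousin} and \ref{thm:approx} are proved in Section 6, and Theorem \ref{thm:dbar}
in Section 7. Sections 8 and 9 deal with cones and with the example. We close with a
remark on abstract Stein spaces.

\section{Rescaling at the Boundary}\label{sec:boxes}

By Forn{\ae}ss' embedding theorem \cite{Fo}, a small Stein neighborhood of $\ol D$ has a
closed holomorphic embedding $\Psi$ into some $\C^{N'}$ with the following property.
There is a smoothly bounded strictly convex domain $D'$ such that $\Psi^{-1}(D')=D$ and
$\Psi$ is transversal to $bD'$. The map $\Psi$ is bi-Lipschitz near $\ol D$. By Taylor's
formula, a change of embedding or of defining function does not affect the boxes, in the
sense that each box of one kind contains a box of the other kind with the same center and
a radius that depends only on $\eps$.

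So, in Sections 2 to 7, we may assume that $Y$ is closed in $\C^N$ and that the real
Hessian of $\rho$ is positive definite on $\C^N$. We also delete the irreducible
components of $Y$ that miss $D$, and replace $\F$ by its image. Then:
\begin{equation}\label{eq:branch}
\text{if $\rho(x)\geq0$, no local branch of $Y$ at $x$ lies in $x+\ker\partial\rho(x)$.}
\end{equation}
Otherwise a whole component would lie in this hyperplane, on which $\rho\geq0$.

Let $D_c=\{\rho<c\}$. We fix $c\in[0,1]$ and use \eqref{eq:box} on $D_c$ with
$\delta=c-\rho$. \emph{No constant will depend on $c$.} Put
\[ q(\zeta,z)=|z-\zeta|^2+|\partial\rho(\zeta)(z-\zeta)|,\qquad
\sigma_\zeta(z)=1+q(\zeta,z)/\delta(\zeta). \]
On $D_2$, the function $q$ is symmetric and satisfies the triangle inequality, both up to
constant factors. Also $|\rho(z)-\rho(\zeta)|\lesssim q(\zeta,z)$. Hence, for
$\zeta,z\in D_c$ and $y\in D_2$,
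\begin{gather}
\delta(z)\lesssim\delta(\zeta)\sigma_\zeta(z),\qquad
\sigma_\zeta(y)\lesssim\sigma_\zeta(z)\sigma_z(y),\label{eq:g1}\\
|y-\zeta|_\zeta\lesssim\sigma_\zeta(y)\lesssim1+|y-\zeta|_\zeta^2,\qquad
|y-\zeta|^2\leq\delta(\zeta)\sigma_\zeta(y).\label{eq:g2}
\end{gather}
Since $|\partial\rho(\zeta)v|\leq|\partial\rho(z)v|+C|z-\zeta||v|$, we also get
\begin{equation}\label{eq:g3}
|v|_\zeta\lesssim\big(\delta(z)\sigma_\zeta(z)/\delta(\zeta)\big)^{1/2}\,|v|_z .
\end{equation}
From now on, $\eps$ is so small that $|\delta-\delta(\zeta)|\leq\delta(\zeta)/4$ on
$B(\zeta,\eps)$. The norms $|\cdot|_z$ are then comparable on each box. So there is a
constant $A\geq1$ such that
\begin{equation}\label{eq:engulf}
B(\zeta,\eps/A)\cap B(\zeta',\eps/A)\neq\emptyset\quad\Longrightarrow\quad
B(\zeta,\eps/A)\subset B(\zeta',\eps).
\end{equation}
We also write $|\cdot|_\zeta$ for the induced norms on forms.

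\section{Division in Degenerating Families}\label{sec:division}

Fix a non-principal ultrafilter on $\mathbb N$. Limits and the words ``almost all $\nu$''
refer to it, and sequences which agree for almost all $\nu$ are identified. The complex
sequences then form a field $\K$, and every bounded sequence converges. A neighborhood is
called \emph{fixed} if it does not depend on $\nu$.

A sequence of holomorphic germs at $0\in\C^n$ is \emph{tame} if it has the form
\[ h_\nu(w)=h(t_\nu,w),\qquad h\in\C\{t,w\},\quad t_\nu\to0, \]
where $t$ stands for any finite number of parameters. The tame sequences form a ring
$\RR$ which contains $\C\{w\}$ and the bounded elements of $\K$. We write
$h_\infty=h(0,\cdot)$ for the limit, and $\K\RR$ for the ring of products $eh$ with
$e\in\K$, $h\in\RR$.

\begin{lem}\label{lem:normalize}
Every non-zero $h\in\RR^r$ can be written as $h=eh'$, where $e\in\K$, $h'\in\RR^r$, and
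one Taylor coefficient of $h'$ equals $1$. In particular $h'_\infty\neq0$.
\end{lem}

\begin{proof}
The Taylor coefficients of $h(t,w)$ with respect to $w$ generate an ideal in $\C\{t\}$.
Finitely many of them, $c_1,\dots,c_k$, generate it. By Krull's intersection theorem,
$h=\sum c_i(t)u_i(t,w)$ with convergent $u_i$. Choose $i$ such that $e_\nu=c_i(t_\nu)$
has the largest modulus for almost all $\nu$. Then $e\neq0$, and
$h/e=\sum(c_j/e)u_j$ is tame.
\end{proof}

So $\RR$ is a domain, and an element of $\K\RR$ lies in $\RR$ exactly if it is bounded on
a fixed neighborhood of $0$.

Now let $0<\delta_\nu\to0$. We introduce a second set of variables by
\[ \xi=\Lambda_\nu w,\qquad
\Lambda_\nu=\mathrm{diag}(\delta_\nu,\delta_\nu^{1/2},\dots,\delta_\nu^{1/2}). \]
Let $\Sc$ be the ring of sequences which are tame in $\xi$. Substitution gives
$\Sc\subset\RR$. The elements of $\K\Sc$ are defined on a fixed neighborhood of $\xi=0$,
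which is very large in terms of $w$. The coordinates $w_j$ belong to $\K\Sc$.

\begin{lem}\label{lem:growth}
If $h\in\K\Sc\cap\RR$, then $|h|\leq C(1+|w|)^m$ on a fixed neighborhood of $\xi=0$, for
some $C$ and $m$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:normalize} in the variables $\xi$. Then $h=eh'$ with $h'\in\Sc$, and
$h'$ has a coefficient $1$, say of order $k$. Cauchy's inequalities in $w$ give
$|e_\nu|\lesssim\delta_\nu^{-k}$. The Taylor polynomial of $h$ of degree less than $2k$
has bounded coefficients in $w$. The remainder is
$O(\delta_\nu^{-k}|\xi|^{2k})=O(|w|^{2k})$.
\end{proof}

\begin{lem}\label{lem:division}
Let $F$ be an $r\times l$ matrix over $\K\Sc$. There are finitely many
\[ G_j=Fc_j\in\RR^r,\qquad c_j\in(\K\Sc)^l, \]
with the following property. For each neighborhood $P$ of $w=0$ there are a neighborhood
$P_1$ and a constant $C$ such that, for almost all $\nu$, every section $g$ of the sheaf
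$F_\nu\OO^l$ over $P$ can be written on $P_1$ as $\sum a_jG_{j,\nu}$, with $a_j$
holomorphic and $|a_j|\leq C\sup_P|g|$.
\end{lem}

\begin{proof}
After multiplication by a scalar, $F$ has entries in $\Sc$. Put
\[ \mathcal N=\RR^r\cap F(\K\RR)^l . \]
The limits of the elements of $\mathcal N$ form a submodule
$\mathcal N_\infty\subset\C\{w\}^r$. Order the monomials $w^\alpha\mathbf e_i$ by the
numbers $L(\alpha,i)=\kappa\cdot\alpha+\kappa_i'$, where the weights are positive and
linearly independent over $\mathbb Q$. Let $\mathfrak N$ be the set of lowest monomials
of non-zero elements of $\mathcal N_\infty$. By Dickson's lemma, it consists of the
multiples of finitely many monomials $m_j$. Choose $G'_j\in\mathcal N$ whose limit has
lowest term $m_j$. We may use the same parameters $t$ for $F$ and all $G_j'$.

\emph{Division with remainder.} For $\theta>0$, consider the Banach space of power series
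with the norm $\|g\|=\sum|g_{\alpha,i}|\theta^{L(\alpha,i)}$. Scalar series carry the norm
$\sum|a_\alpha|\theta^{\kappa\cdot\alpha}$. Choose $\theta$ so small that the closed
polydisc $\ol P_\theta=\{|w_i|\leq\theta^{\kappa_i}\}$ lies in $P$ and that, for $t$ near
$0$, the columns of $F(t)$ have finite norm and
\[ \|G_j'(t)-m_j\|\leq\tfrac12\|m_j\| . \]
Assign each monomial in $\mathfrak N$ to one $m_j$ which divides it. This splits every
$g$ as $\sum a_jm_j+R$, where $R$ has no monomial in $\mathfrak N$ and
$\|g\|=\sum\|a_j\|\|m_j\|+\|R\|$. A Neumann series now gives
\[ g=\sum a_jG'_j(t)+\Rem_tg , \]
where $\Rem_tg$ has no monomial in $\mathfrak N$. The $a_j$ and $\Rem_tg$ are given by
uniformly bounded linear operators which are holomorphic in $t$.

\emph{The remainder vanishes.} Let $F_i$ be a column of $F$ and $w^\beta$ a monomial. The
sequence $\Rem_{t_\nu}(w^\beta F_i(t_\nu))$ is tame and lies in $\mathcal N$. If it were
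not zero, Lemma \ref{lem:normalize} would produce a non-zero element of
$\mathcal N_\infty$ without monomials in $\mathfrak N$. That is impossible.

The Taylor coefficients of all these remainders are holomorphic in $t$ on one
neighborhood of $0$. Near $0$, finitely many of them define their common zero set. So,
for almost all $\nu$, they all vanish at $t_\nu$. By continuity,
$\Rem_{t_\nu}(F_\nu b)=0$ for every $b$ which is holomorphic near $\ol P_\theta$. By
Cartan's Theorem B, our section $g$ is of the form $F_\nu b$. As
$\|g\|\lesssim\sup_P|g|$, the $G_j'$ have the required division property.

\emph{Passage to $\K\Sc$.} Write $eG_j'=Fc_j'$ with $c'_j\in\RR^l$ and a bounded
$e\in\K\setminus\{0\}$. Enlarge the parameters so that $e$, $\Lambda$, $c_j'$, $G_j'$ and
$F=F(t,\xi)$ all come from germs in $t$. Let $\mathfrak p\subset\C\{t\}$ be the ideal of
germs which vanish at almost all $t_\nu$. The $w$-coefficients of
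$eG_j'-F(t,\Lambda w)c'_j$ lie in $\mathfrak p$.

Put $R_0=\C\{t,\xi\}[w]$ and $R_1=\C\{t,\xi,w\}$. Let $\mathcal P\subset R_0^r$ be the sum
of $FR_0^l$, $\mathfrak pR_0^r$ and $(\xi-\Lambda w)R_0^r$. We have just seen that
$eG_j'\in\mathcal PR_1$. The ring $R_1$ is flat over $R_0$, because it has the same
completion as the localization of $R_0$ at the origin. Therefore
$G'_j\in(\mathcal P:e)R_1$. Let $Q_i$ be finitely many generators of $(\mathcal P:e)$,
and put $G_i=Q_i(t_\nu,\Lambda_\nu w,w)$. These sequences are tame and lie in
$F(\K\Sc)^l$, and each $G_j'$ is a combination of them with coefficients in $\RR$. So
they have the division property, too.
\end{proof}

\section{Separation of Sheets and Uniform Generators}\label{sec:gen}

We keep the notation of Section \ref{sec:division}. The next lemma provides bounded
functions which tell the sheets of a collapsing covering apart.

\begin{lem}\label{lem:sheets}
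Let $p\in\Sc[y]$ be monic of degree $\mu$ with non-zero discriminant. Then there are
$E_1,\dots,E_\mu\in\K\Sc[y]/(p)$ whose characteristic polynomials have coefficients in
$\RR$, such that $\Tr(E_iE_j)\in\RR$ and $\Delta=\det\Tr(E_iE_j)$ has a non-zero limit.
\end{lem}

\begin{proof}
The bounded sequences form a valuation ring of $\K$. Its value group is divisible,
because roots exist in $\K$. Extend the valuation $v$ to $\K\Sc$ by $v(eh')=v(e)$ whenever
$h'\in\RR$ and $h'_\infty\neq0$. By Lemma \ref{lem:normalize} this defines a valuation,
and $v(h)\geq0$ means $h\in\RR$. Extend it to the field of fractions $L$, with valuation
ring $L^\circ$ and maximal ideal $\mathfrak m$. The value group is unchanged, and the
residue field contains $\C$.

We use the following facts from valuation theory (\cite{En}, \S18 and \S20). In residue
characteristic zero, the degree of a finite extension equals $\sum e_if_i$, summed over
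the extensions of the valuation. If in addition all ramification indices $e_i$ are $1$,
then the integral closure of the valuation ring is a free module, and its reduction
modulo $\mathfrak m$ is the product of the residue fields. Here $e_i=1$ because the value
group is divisible.

The algebra $L[y]/(p)$ is a product of fields. So the integral closure of $L^\circ$ in it
has a basis $E_1,\dots,E_\mu$ whose discriminant is a unit. We can clear denominators
with an element of $\K\Sc$ of value $0$. The traces and characteristic polynomials then
have their coefficients in $\K\Sc\cap L^\circ\subset\RR$, and $v(\Delta)=0$.
\end{proof}

Let $V$ be a finite dimensional vector space with a fixed norm $|\cdot|$. A family of
norms $|\cdot|_\zeta$ on $V$, depending on $c$ and on $\zeta\in D_c$, is called
\emph{moderate} if
\[ \delta(\zeta)^\kappa|v|\lesssim|v|_\zeta\lesssim|v| \]
for some integer $\kappa$. Let $Z$ be either $Y$ or $\C^N$, and let
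$\G\subset\wt\OO_Z\otimes V$ be a coherent subsheaf. For a finite dimensional space $W$
of global sections of $\G$ and an integer $m\geq0$, we define
\begin{equation}\label{eq:norm}
|F|_\zeta=\sup_{z\in Z^*\cap D_2}|F(z)|_\zeta\,\sigma_\zeta(z)^{-m},\qquad F\in W .
\end{equation}
These are again moderate norms. Let $\varphi:W\otimes\OO_{\C^N}\to\G$ be the evaluation
map, $(\varphi a)(z)=a(z)(z)$. Then $|(\varphi a)(z)|_z\leq|a(z)|_z$.

\begin{thm}\label{thm:gen}
Let $V$ carry moderate norms, and let $\G$ and $\eps$ be given. Then there are $W$, $m$,
$\eps'>0$ and $C$ such that the following holds for all $c$ and all $\zeta\in D_c$. Every
section $g$ of $\G$ over $B(\zeta,\eps)$ equals $\varphi a$ on $B(\zeta,\eps')$, where
$a:B(\zeta,\eps')\to W$ is holomorphic and
\[ \sup|a|_\zeta\leq C\sup|g|_\zeta . \]
\end{thm}

\begin{proof}
Choose global sections $f_1,\dots,f_l$ which generate $\G$ near $\ol D_2$. Let $W^{(k)}$
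be spanned by the $z^\alpha f_i$ with $|\alpha|\leq k$. The assertion for $W=W^{(k)}$,
$m=C=k$ and $\eps'=1/k$ becomes weaker as $k$ grows. Suppose that it fails for $k=\nu$ at
$c_\nu$, $\zeta_\nu$, and let $\delta_\nu=c_\nu-\rho(\zeta_\nu)$. We get a contradiction
if we show that one $k$ works for infinitely many $\nu$. So we may pass to subsequences.

Let $\zeta_\nu\to x$. If $\delta_\nu$ stays away from $0$, then Cartan's Theorem B and
the open mapping theorem give such a $k$. So let $\delta_\nu\to0$. Then $\rho(x)\geq0$.
We may assume that $x\in Z$, since otherwise the boxes miss $Z$.

\smallskip
\emph{Step 1: A projection which is finite at both scales.} Take linear coordinates
$z=(z_1,z')$ centered at $x$ such that $\partial\rho(x)=dz_1$. Then
$\partial\rho(\zeta_\nu)$ is proportional to a linear form $\ell_\nu$ with
$\ell_\nu\to z_1$. The rescaled coordinates
\[ \wt z_1=\ell_\nu(z-\zeta_\nu)/\delta_\nu,\qquad
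\wt z\,'=(z'-\zeta'_\nu)/\delta_\nu^{1/2} \]
satisfy $|\wt z|\approx|z-\zeta_\nu|_{\zeta_\nu}$. Let $Z_\nu$ be the image of $Z$ in the
unit ball of these coordinates. The number of isolated points in the intersection of
$Z\cap\ol D_2$ with an affine subspace is uniformly bounded \cite{Ga}. Hence, by
Wirtinger's formula, the $Z_\nu$ have bounded volume. By Bishop's theorem \cite{Bi}, we
may assume that they converge to an analytic set $Z_\infty$ of dimension $n$, or to the
empty set. From here on we use the ultrafilter.

By \eqref{eq:branch}, $Z\cap\{z_1=0\}$ has dimension $n-1$ at $x$. So generic linear forms
$\lambda_1,\dots,\lambda_n$ have two properties. First, $x$ is an isolated point of its
fibre under
\[ \pi_\infty=(z_1,\lambda_2(z'),\dots,\lambda_n(z')):Z\to\C^n . \]
Second, the kernel of
\[ w=(\wt z_1+\lambda_1(\wt z\,'),\lambda_2(\wt z\,'),\dots,\lambda_n(\wt z\,')) \]
meets $Z_\infty$ near $0$ at most in $0$. The affine maps
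$\pi_\nu:z\mapsto\xi=\Lambda_\nu w$ converge to $\pi_\infty$.

Regard the coefficients of $\pi_\nu-\pi_\infty$ as parameters. By the first property, the
$\pi_\nu$ belong to a holomorphic family of branched coverings of one degree $\mu$. They
map neighborhoods of $x$ in $Z$, all containing a fixed one, onto a fixed neighborhood of
$\xi=0$. In particular, traces of fixed weakly holomorphic functions lie in $\Sc$. By
Weierstrass division, finitely many fixed sections $g_i$ of the form $z^\alpha f_j$
generate all the direct images $\pi_{\nu*}\G$.

\smallskip
\emph{Step 2: Generators.} Let $y$ be a linear function which separates the points of a
generic fibre of $\pi_\infty$. Apply Lemma \ref{lem:sheets} to its characteristic
polynomial. We obtain functions $E_i$ on the covering which are bounded on all sheets
over a fixed neighborhood of $w=0$. Choose isomorphisms $H_\nu:V\to\C^r$ with
$|H_\nu v|\approx|v|_{\zeta_\nu}$, and define
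\[ T:\pi_{\nu*}\G\to\OO^{r\mu},\qquad Tg=\big(\Tr(E_i\,H_\nu g)\big)_{i=1}^\mu . \]
If $(A_{ij})$ is the adjugate of the matrix $(\Tr E_iE_j)$, then
\begin{equation}\label{eq:cramer}
\Delta\cdot H_\nu g=\sum_{i,j}A_{ij}E_j\Tr(E_i\,H_\nu g).
\end{equation}
So $T$ is injective. Its image is $F_\nu\OO^{l'}$, where the matrix $F$ has the columns
$Tg_i$ and entries in $\K\Sc$. Lemma \ref{lem:division} gives vectors $G_j=Fc_j$. Put
$\Gamma_j=\sum_ic_{ji}(\xi)g_i$. These are sections of $\G$ on a fixed neighborhood of
$x$, and $T\Gamma_j=G_j$.

Let $s_k$ be the $k$-th elementary symmetric function of the values which a component of
$H_\nu\Gamma_j$ takes on a fibre. Then $s_k\in\K\Sc$. By \eqref{eq:cramer},
$\Delta^ks_k$ is bounded near $w=0$. Since $\Delta_\infty\neq0$, it follows that
$s_k\in\RR$. By Lemma \ref{lem:growth} and \eqref{eq:g2}, there is an $m_0$ with
\begin{equation}\label{eq:gamma}
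|\Gamma_j(z)|_{\zeta_\nu}\lesssim\sigma_{\zeta_\nu}(z)^{m_0}
\quad\text{on a fixed neighborhood of $x$.}
\end{equation}

\emph{Step 3: Division.} By the second property in Step 1, there is a small polydisc
$P\times P''$, in coordinates $(w,\wt z\,'')$, such that $Z_\infty$ misses
$\ol P\times bP''$. For almost all $\nu$, the same holds for $Z_\nu$, and we may assume
that the polydisc lies in $B(\zeta_\nu,\eps)$. The part of $Z$ inside it is then open and
closed in the part of the covering over $P$.

Let $g$ be a section over $B(\zeta_\nu,\eps)$. Restrict it to the polydisc and extend it
by $0$ to the other sheets over $P$. If $P$ is small, then
$\sup_P|Tg|\lesssim\sup|g|_{\zeta_\nu}$. Lemma \ref{lem:division} and the injectivity of
$T$ give, for a fixed $\eps'$,
\begin{equation}\label{eq:local}
g=\sum a_j\Gamma_j\ \text{ on } Z\cap B(\zeta_\nu,\eps'),\qquad
|a_j|\lesssim\sup|g|_{\zeta_\nu},
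\end{equation}
where the $a_j$ are holomorphic functions of $w$.

\smallskip
\emph{Step 4: Truncation.} Let $b=m_0+\kappa$. By \eqref{eq:gamma},
$|\Gamma_j|\lesssim\delta_\nu^{-b}$ on a fixed neighborhood of $x$. By the open mapping
theorem, $\Gamma_j=\sum h_{ji}f_i$ on a fixed ball around $x$, with
$|h_{ji}|\lesssim\delta_\nu^{-b}$. Replace each $h_{ji}$ by its Taylor polynomial of
degree $2b+1$ at $\zeta_\nu$. This gives sections $F_j\in W^{(2b+1)}$. On a smaller fixed
ball,
\[ |F_j-\Gamma_j|_{\zeta_\nu}\lesssim\delta_\nu^{-b}|z-\zeta_\nu|^{2b+2}
\leq\delta_\nu\,\sigma_{\zeta_\nu}^{b+1}. \]
On the rest of $D_2$ we have
$|F_j|_{\zeta_\nu}\lesssim\delta_\nu^{-b}\lesssim\sigma_{\zeta_\nu}^b$. So the norms
\eqref{eq:norm} of the $F_j$ are bounded if $m\geq b+1$.

Finally, apply \eqref{eq:local} to $\Gamma_j-F_j$. It shows that
$F_j=\sum_iM_{ji}\Gamma_i$ on $B(\zeta_\nu,\eps')$ with a holomorphic matrix
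$M=\mathrm{Id}+O(\delta_\nu)$. Inverting $M$, we see that \eqref{eq:local} holds with
$F_j$ in place of $\Gamma_j$. Thus one $k$ works for almost all $\nu$.
\end{proof}

\section{The Cousin Problem on Boxes}\label{sec:cousinboxes}

In this section, either $\gamma=-1$ or $0<\gamma<1/2$. The letter $\tau$ runs through the
powers of $2$ below a fixed bound. We note that a series $\sum v_\tau$ with
\begin{equation}\label{eq:interp}
\sup|v_\tau|\lesssim\tau^\gamma,\qquad\|v_\tau\|_{C^\beta}\lesssim\tau^{-a},\qquad\gamma>0,
\end{equation}
is H\"older continuous with exponent $\beta\gamma/(a+\gamma)$.

\begin{lem}\label{lem:kernel}
Let $W$ carry moderate norms such that
\begin{equation}\label{eq:mono}
|F|_z\lesssim\sigma_\zeta(z)^{m}|F|_\zeta\qquad(z,\zeta\in D_c)
\end{equation}
for some $m$. Let $b$ be a smooth $\dq$-closed $W$-valued $(0,p)$-form on $D_c$, where
$p\geq1$, with $|b(z)|_z\leq\delta(z)^\gamma$. Then $\dq v=b$ has a smooth solution with
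the following bounds. If $p\geq2$ or $\gamma=-1$, then
$|v(z)|_z\lesssim\delta(z)^\gamma$. Otherwise $v=\sum v_\tau$, where
$|v_\tau(z)|_z\lesssim\tau^\gamma$ and
$\|v_\tau\|_{C^{1/2}(\ol D_c)}\lesssim\tau^{-a}$ for some $a$.
\end{lem}

\begin{proof}
Put $\Phi=\delta(\zeta)+\partial\rho(\zeta)(\zeta-z)$. By strict convexity,
$\operatorname{Re}\Phi\gtrsim\delta(\zeta)+\delta(z)+|\zeta-z|^2$. Hence
$|\Phi|\approx\delta(\zeta)\sigma_\zeta(z)$. Let $Q=\partial\rho(\zeta)/\delta(\zeta)$,
$s=\langle d\zeta,\zeta-z\rangle_\zeta$ and $R=|\zeta-z|_\zeta$. The weighted Koppelman
formula \cite{BA} says that, for suitable constants $c_j$, the kernel
\[ k=\sum_{j=0}^{N-1}c_j\Big(\frac{\delta(\zeta)}{\Phi}\Big)^{M+j}
\frac{s\wedge(\dq s)^{N-1-j}\wedge(\dq Q)^j}{R^{2(N-j)}} \]
defines an operator $\mathbf K$ with $f=\dq\mathbf Kf+\mathbf K\dq f$ for smooth
compactly supported $(0,p)$-forms $f$ on $D_c$, $p\geq1$. The exponent $M$ is at our
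disposal.

Measure all differentials in the norm at $\zeta$. We have
$|\partial\rho|_\zeta\leq\delta(\zeta)$, and a covector of Euclidean length $1$ has norm
at most $\delta(\zeta)^{1/2}$. So $\dq Q$ and the first derivatives of the metric
\eqref{eq:box} are bounded. Therefore $|s|_\zeta\lesssim R$,
$|\dq s|_\zeta\lesssim1+R$, and
\[ |k|_\zeta\lesssim\sigma_\zeta(z)^{-M}(1+R^{1-2N}). \]
Now pass to the norms at $z$, using \eqref{eq:g3} for each of the $p-1$ differentials
$d\ol z$ and \eqref{eq:mono} for the values. This gives
\[ |\mathbf Kf(z)|_z\lesssim\int\Big(\frac{\delta(z)}{\delta(\zeta)}\Big)^{\theta}
\frac{1+R^{1-2N}}{\sigma_\zeta(z)^{M'}}\,|f(\zeta)|_\zeta\,
\frac{dV(\zeta)}{\delta(\zeta)^{N+1}} , \]
where $\theta=1/2$ for $p\geq2$ and $\theta=0$ for $p=1$. We can make $M'$ as large as we
like.

Consider the layer $\delta(\zeta)\approx\tau$. Its part where $\sigma_\zeta(z)\leq t$ has
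measure $O(t^{N+1})$ with respect to $\delta^{-N-1}dV$. On the layer,
$\sigma_\zeta(z)\gtrsim\delta(z)/\tau$ by \eqref{eq:g1}. The singularity at $R=0$ is
uniformly integrable. So, if $|f|_\zeta\lesssim\delta^\gamma$, the layer contributes at
most a constant times
\begin{equation}\label{eq:layer}
\tau^\gamma\,(\delta(z)/\tau)^\theta\,\min\{1,\tau/\delta(z)\}^3 .
\end{equation}
Cut-off functions which depend on $\delta/\tau$ have bounded differential in the norms
$|\cdot|_\zeta$. Hence \eqref{eq:layer} shows that the Koppelman formula remains valid
for $b$. Put $v=\mathbf Kb$. It is smooth, as the substitution $\zeta\mapsto\zeta-z$ near
the diagonal shows. If $\gamma<\theta$, the sum of the terms \eqref{eq:layer} is
$O(\delta(z)^\gamma)$.

If $p=1$ and $\gamma>0$, let $v_\tau$ be the integral over one layer. It is
$O(\tau^\gamma)$ by \eqref{eq:layer}. On the layer, the Euclidean norms of $k$ and
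$\nabla_zk$ are at most $\tau^{-a}|\zeta-z|^{1-2N}$ and $\tau^{-a}|\zeta-z|^{-2N}$ for
some $a$ and all $z\in\ol D_c$. This gives the H\"older bound.
\end{proof}

\begin{thm}\label{thm:boxes}
Let $\F\subset\wt\OO_Y^{\,r}$ be coherent. For each $\zeta\in D_c$, let $u_\zeta$ be a
$\C^r$-valued function on $Y^*\cap B(\zeta,\eps)$. Assume that on overlaps
$u_\zeta-u_{\zeta'}$ is a section of $\F$ bounded by $\delta(\zeta)^\gamma$. Then there
is a function
\[ u=\sum\chi_ju_{\zeta_j}-v\quad\text{on }Y^*\cap D_c \]
such that all $u-u_\zeta$ are sections of $\F$. Here $(\chi_j)$ is a smooth partition of
unity with $\supp\chi_j\subset B(\zeta_j,\eps)$ and $\sum|d\chi_j|_z\lesssim1$, and:
\begin{itemize}
\item if $\gamma=-1$, then $|v|\lesssim\delta^{-1}$;
\item if $\gamma>0$, then $|v|\lesssim1$, and for $\F\subset\OO_Y^r$ the function $v$ is
H\"older continuous on the closure of $Y\cap D_c$.
\end{itemize}
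The constants depend on $\F$, $\eps$ and $\gamma$, but not on $c$ or on the data.
\end{thm}

\begin{proof}
Put $\G_0=\F$ and $\eps_0=\eps$, and give $\C^r$ a constant norm. For $p=0,\dots,N-1$,
apply Theorem \ref{thm:gen} to $\G_p$ and the radius $\eps_p/A$. This gives a space $W_p$
with moderate norms and a radius $\eps_{p+1}\leq\eps_p/A$. Let
$\G_{p+1}\subset W_p\otimes\OO_{\C^N}$ be the kernel of
$\varphi:W_p\otimes\OO\to\G_p$. So $Z=Y$ in the first step and $Z=\C^N$ afterwards. By
\eqref{eq:norm}, \eqref{eq:g1} and induction, every $W_p$ satisfies \eqref{eq:mono}.

By the usual Whitney construction, $D_c$ has a covering with bounded overlap by boxes
$B_j=B(\zeta_j,\eps_N/A)$, and a subordinate partition of unity $\chi_j$ with
$|d\chi_j|_z\lesssim1$. Write $u_j=u_{\zeta_j}$.

\emph{Lifting the cocycle.} For $1\leq p\leq N$ and
$B_{j_0}\cap\dots\cap B_{j_p}\neq\emptyset$, we choose holomorphic maps
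$h_{j_0\dots j_p}:B(\zeta_{j_0},\eps_p)\to W_{p-1}$ of norm $O(\delta^\gamma)$ such that
\[ \varphi h_{j_0j_1}=u_{j_1}-u_{j_0},\qquad
\varphi h_{j_0\dots j_p}=\sum_{i=0}^p(-1)^ih_{j_0\dots\widehat{j_i}\dots j_p}
\quad(p\geq2). \]
This is possible by induction. Indeed, by \eqref{eq:engulf} and \eqref{eq:mono}, the right
hand side is defined and of norm $O(\delta^\gamma)$ on $B(\zeta_{j_0},\eps_{p-1}/A)$. It
is a section of $\G_{p-1}$, for $p\geq2$ because the coboundary of a coboundary vanishes.
Put
\[ a_p=\sum\chi_{j_0}\,\dq\chi_{j_1}\wedge\dots\wedge\dq\chi_{j_p}\,h_{j_0\dots j_p}. \]
Then $|a_p|_z\lesssim\delta^\gamma$. Since $\sum\dq\chi_j=0$, we have
$\varphi a_{p+1}=\dq a_p$ for $p<N$. For reasons of degree, $\dq a_N=0$.

\emph{Solving backwards.} Start with $b_N=a_N$. Given $b_p$, solve $\dq v_p=b_p$ by Lemma
\ref{lem:kernel}, and for $p\geq2$ put $b_{p-1}=a_{p-1}-\varphi v_p$. Since
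$\varphi\circ\varphi=0$, the form $b_{p-1}$ is closed, and its norm is
$O(\delta^\gamma)$. Finally, let $v=\varphi v_1$. The estimates for $v$ follow from Lemma
\ref{lem:kernel}. If $\F\subset\OO_Y^r$, the elements of $W_0$ are Lipschitz functions,
and \eqref{eq:interp} gives the H\"older continuity.

It remains to see that $u-u_k$ is a section of $\F$ over $B_k$. We have
$u-u_k=\varphi h$ with $h=\sum\chi_jh_{kj}-v_1$, and
\[ \dq h=\varphi v_2-\sum_{i,j}\chi_i\,\dq\chi_j\,(h_{ij}-h_{kj}+h_{ki}) \]
(with $v_2=0$ if $N=1$). So $\dq h$ is a closed form with coefficients in
$\G_1\cdot\mathcal C^\infty$. By Malgrange's theorem \cite{Ma}, $\mathcal C^\infty$ is
flat over $\OO$. Hence such forms make up a resolution of $\G_1$. So locally
$\dq h=\dq h'$ with $h'\in\G_1\cdot\mathcal C^\infty$, and
$\varphi h=\varphi(h-h')$ is a section of $\F$.
\end{proof}

\section{Bounded Cousin Problems and Approximation\\
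(Theorems \ref{thm:cousin} and \ref{thm:approx})}

\begin{proof}[Proof of Theorem \ref{thm:cousin}]
Let $c=0$ and $|g_{ij}|\leq1$. We may take the $U_l$ to be open in $\C^N$. Choose
$\psi_l\in C_c^\infty(U_l)$ with $\sum\psi_l=1$ near $\ol\Omega$, and put
$\wt g_i=\sum_l\psi_lg_{li}$. Then $\wt g_j-\wt g_i=g_{ij}$. Take $\eps$ so small that
$\sum\psi_l=1$ on every box which meets $\Omega$, and that every box which meets
$\supp\psi_l$ lies in $U_l$. On $\Omega\cap B(\zeta,\eps)\cap U_i$, define
\[ u_\zeta=\sum_l\big(\psi_l-\psi_l(\zeta)\big)g_{li}. \]
This does not depend on $i$, and $|u_\zeta|\lesssim\delta(\zeta)^{1/2}$. The differences
$u_\zeta-u_{\zeta'}$ and $\wt g_i-u_\zeta$ are sections of $\F$. Apply Theorem
\ref{thm:boxes} with $\gamma=1/4$. Then $g_i=\wt g_i-u$ solves the problem with bounds.

In the continuous case, $\sum\chi_ju_{\zeta_j}$ is continuous on $\Omega$ and tends to
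$0$ at $bD$. As $v$ is continuous on $\ol\Omega$, so is $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
(a) Extend $g\in A(\Omega)$ to a function on $\C^N$ with compact support and modulus of
continuity $\varpi$. We work on $D_c$ for small $c>0$, with $\delta=c-\rho$. If
$\delta(\zeta)\geq2c$, then $B(\zeta,\eps)\subset D$, and we put $u_\zeta=g$. Otherwise
we let $u_\zeta$ be the constant $g(\zeta)$. The differences $u_\zeta-u_{\zeta'}$ are
holomorphic on $Y$, and they vanish unless $\delta(\zeta)\leq4c$. So they are bounded by
$4c\,\varpi(4\sqrt c)/\delta(\zeta)$.

Theorem \ref{thm:boxes}, with $\F=\OO_Y$ and $\gamma=-1$, gives a holomorphic function
$u$ on $Y\cap D_c$. Since $\delta\geq c$ on $\Omega$,
\[ \sup_\Omega|u-g|\lesssim\varpi(4\sqrt c). \]
By Cartan's Theorem B, $u$ extends to $D_c$. Now let $c\to0$.

If $g\in H^\infty(\Omega)$, use $0$ in place of the constants $g(\zeta)$. Then
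$|u-g|\lesssim(c/\delta)\sup|g|$ on $\Omega$, which proves the second assertion.

(b) Let $g(p)=0$. On a small neighborhood $U_0$ of $p$, write
$g=\sum(z_j-p_j)g^0_j$ with a bounded holomorphic vector $g^0$. Cover the rest of
$\ol\Omega$ by the sets $U_i=\{|z_i-p_i|>\eps\}$, and put
$g^i=\mathbf e_i\,g/(z_i-p_i)$ there. The differences $g^j-g^i$ form a bounded cocycle in
the sheaf $\F\subset\OO_Y^N$ of relations among the $z_j-p_j$. Split it as $g_j-g_i$ by
Theorem \ref{thm:cousin}. The vectors $g^i-g_i$ glue to the desired solution, which is
continuous on $\ol\Omega$ if $g$ is.
\end{proof}

\section{Bounded and H\"older Continuous Solutions\\ (Theorem \ref{thm:dbar})}

Let $\pi:M\to Y$ be a desingularization. If $\omega$ is a bounded form on $Y^*$, then
$\pi^*\omega$ is locally bounded on $M$. A $\dq$-equation between locally bounded forms
extends across the exceptional set (\cite{Ru1}, Theorem 3.2). The next lemma follows an
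argument in Section 7 of \cite{Ru1}.

\begin{lem}\label{lem:fibres}
{\rm(a)} Let $\omega$ be a bounded $(0,1)$-form, and let $v$ be a bounded solution of
$\dq v=\pi^*\omega$ on an open subset of $M$. Then $v$ is locally of class $C^{1/2}$, and
it is holomorphic along every holomorphic disc in a fibre of $\pi$.

{\rm(b)} If $Y$ is normal, there is $\beta>0$ such that
$\|u\|_{C^\beta}\lesssim\sup|u|+\sup|\dq u|$ for all functions $u$ on $Y^*$ with support
in $D$.
\end{lem}

\begin{proof}
(a) The regularity is classical. If $\mathbf t$ is tangent to the disc at $p$, then, in a
chart,
\[ |\pi^*\omega(p')(\ol{\mathbf t})|\lesssim|d\pi(p')\mathbf t|\lesssim|p'-p| . \]
So the mollification of $v$ at scale $s$ satisfies the Cauchy--Riemann equation along the
disc up to an error $O(s)$. Let $s\to0$.

(b) The fibres are compact and connected. By (a), $\pi^*u$ is constant on each of them.
By {\L}ojasiewicz' inequality, a pair $(p,p')$ in a compact part of $M\times M$ has
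distance $O(|\pi p-\pi p'|^{2\beta})$ from $M\times_YM$, for some $\beta>0$. Now use the
$C^{1/2}$-estimate on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dbar}]
(a) The differences of bounded local solutions $\eta_i$ form a bounded cocycle in
$\wt\OO_Y$. Split it by Theorem \ref{thm:cousin}. The functions $\eta_i-g_i$ then glue to
a bounded solution.

(b) We may assume that $\gamma<1/2$. By \eqref{eq:engulf}, after shrinking $\eps$, the
local solutions exist for all centers $\zeta\in D$. Take them as the $u_\zeta$ in Theorem
\ref{thm:boxes}, with $\F=\wt\OO_Y$. Then $\eta=u$ is a bounded solution.

(c) Now $\wt\OO_Y=\OO_Y$, so the function $v$ in Theorem \ref{thm:boxes} is H\"older
continuous. The other term $u'=\sum\chi_ju_{\zeta_j}$ satisfies
$|u'|\lesssim\delta^\gamma$ and $|\dq u'|\lesssim1/\delta$. Cut $u'$ into pieces supported
in the layers $\delta\approx\tau$. By Lemma \ref{lem:fibres}(b), they satisfy
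\eqref{eq:interp} with $a=1$. So $\eta$ is H\"older continuous.

Conversely, if $\eta\in C^\beta(\ol\Omega)$ is a solution, then the solutions
$\eta-\eta(\zeta)$ satisfy $(*)$ with $\gamma=\beta/2$.
\end{proof}

\section{Products of Cones with $\C^k$\\ (Theorem \ref{thm:cone})}

We return to the given embedding and write $z=(x,y)$ with $x\in C_X$ and $y\in\C^k$.
Assume first that $H^1(X,\OO(\mu))=0$ for all $\mu\geq1$. We claim:
\begin{itemize}
\item[$(**)$] For each $R>0$ there are $r,C>0$ with the following property. If $a\in Y$
and $\omega$ is $\dq$-closed on $Y^*\cap\{|z-a|<R\}$, then there is a solution on
$Y^*\cap\{|z-a|<r\}$ which is bounded by $C\sup|\omega|$.
\end{itemize}

Let $a=0$. Take for $M$ the product of $\C^k$ with the total space of $\OO_X(-1)$.
Algebraically, $R^1\pi_*\OO_M$ is given by the module
\[ \bigoplus_{\mu\geq0}H^1(X,\OO(\mu))\otimes\C[y]=H^1(X,\OO)\otimes\C[y]. \]
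By the comparison theorem for projective morphisms and Cartan's Theorem B, a class in
$H^1(\pi^{-1}\{|z|<R\},\OO)$ therefore vanishes if its restrictions to the fibres
$X\times\{y\}$ do. The class of $\pi^*\omega$ is given by the differences of local
solutions. By Lemma \ref{lem:fibres}(a), these solutions are holomorphic on the fibres,
so the restrictions vanish. Hence $\pi^*\omega$ has a continuous solution, and the open
mapping theorem gives the estimate on a smaller ball.

By translation, $(**)$ follows for all $a$ close to $S$. Outside a neighborhood of $S$,
the set $Y$ is a graph with uniform bounds over balls of fixed size, by homogeneity.
There $(**)$ is classical.

Now we verify $(*)$ with $\gamma=1/2$ for a bounded closed form $\omega$. For $\zeta$ in a
compact subset of $\Omega$, it follows from $(**)$.

Let $\zeta$ be close to a point of $bD\cap Y^*$. In a holomorphic chart of $Y$, the traces
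of the boxes are comparable to ellipsoids with axes $O(\delta^{1/2})$, by Taylor's
formula. Mapping such an ellipsoid to a ball turns $\omega$ into a form of size
$O(\delta^{1/2})$. The classical estimate applies.

Let $\zeta=(x_*,y_*)$ be close to a point of $bD\cap S$. By transversality, we may assume
that $\partial\rho/\partial y_1$ is bounded away from $0$. The map
\[ z\mapsto\Big(\frac{x}{\delta^{1/2}},\ \frac{\partial\rho(\zeta)(z-\zeta)}{\delta},\
\frac{y_2-y_{*2}}{\delta^{1/2}},\dots,\frac{y_k-y_{*k}}{\delta^{1/2}}\Big),
\qquad\delta=\delta(\zeta), \]
is an automorphism of $Y$. It takes $B(\zeta,\eps)$ to a set comparable to a ball, and
$\omega$ to a form of size $O(\delta^{1/2})$. So $(**)$ applies. Theorem \ref{thm:dbar}
now gives the sufficiency and the H\"older continuity.

Conversely, let $\alpha$ be a smooth form which represents a non-zero class in
$H^1(X,\OO(\mu))$, with $\mu\geq1$. It defines a closed form on $C_X\setminus\{0\}$ which
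is homogeneous of degree $\mu$ and vanishes on the lines through $0$. This form is
$O(|x|^{\mu-1})$, so its pull-back to $\Omega^*$ is bounded. A solution would be smooth on
$\Omega^*$. Restrict it to a slice $y=y_0$ with $(0,y_0)\in D$, and take the $\mu$-th
Fourier coefficient under the circle action near $x=0$. The result is holomorphic on the
punctured lines, hence homogeneous of degree $\mu$. So it is a section of $\OO(\mu)$ whose
$\dq$ is $\alpha$, a contradiction. This proves Theorem \ref{thm:cone}.

\section{An Example with Rational Singularities\\ (Theorem \ref{thm:example})}

In $\C^2\times\C^5\times\C$, with coordinates $(x,y,t)$, consider
\[ Y=\{x_1^4+x_2^4=y_1^9+\dots+y_5^9\},\qquad D=\{|x|^2+|y|^2+|t-1|^2<1\}. \]
The singular set of $Y$ is the $t$-axis, which is transversal to $bD$. Since
$2/4+5/9>1$, the singularities are rational \cite{Fl}. So $Y$ is normal and
$R^1\pi_*\OO_M=0$. Hence every bounded closed $(0,1)$-form on $\Omega^*$ has a bounded
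solution near each point of $\Omega$.

Let $\tau_1,\dots,\tau_4$ be the roots of $1+\tau^4$. Choose $\chi\in C_c^\infty(\C)$
equal to $1$ near $\tau_1$ and to $0$ near the other roots. On $D$ we have
$\operatorname{Re}t>0$ and $|y|^2\leq2|t|$. Put
\[ \eta_0=t^{-9/8}x_1^2\,\chi(x_2/x_1),\qquad\omega=\dq\eta_0 . \]
On the support of $\omega$ in $Y$,
\[ |x|^4\lesssim|x_1^4+x_2^4|\lesssim|y|^9\lesssim|t|^{9/2}. \]
Thus $|\omega|\lesssim|t|^{-9/8}|x|$ is bounded on $\Omega^*$.

Suppose that there is a bounded solution $\eta$. By normality, $h=\eta_0-\eta$ is
holomorphic on $\Omega$. For small real $t>0$, the four discs
\[ s\mapsto(s,\tau_js,0,t),\qquad|s|\leq\sqrt t/2, \]
lie in $\Omega$. Let $h_j$ be the coefficient of $s^2$ in the restriction of $h$ to the
$j$-th disc. By Cauchy's inequalities,
\[ h_1=t^{-9/8}+O(1/t),\qquad h_j=O(1/t)\quad(j\neq1). \]
On the other hand, $h$ extends holomorphically to a neighborhood of $(0,0,t)$ in $\C^8$.
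So $h_j=P(\tau_j)$ for a polynomial $P$ of degree at most $2$. Since
$\sum_j\tau_j^k=0$ for $k=1,2,3$, we get $\sum_j\tau_jh_j=0$. Therefore
$t^{-9/8}=O(1/t)$ as $t\to0$, which is false. This proves Theorem \ref{thm:example}.

\section{A Remark on Abstract Stein Spaces}\label{sec:stein}

Let $Y$ be a reduced Stein space of pure dimension and $\Omega=\{\rho<0\}$, where $\rho$
is a smooth strictly plurisubharmonic exhaustion function. We do not assume that $0$ is a
regular value. Embed $\{\rho<1\}$ into some $\C^N$ as the zero set of entire functions
$f_1,\dots,f_l$. Extend $\rho$ to a strictly plurisubharmonic function on a neighborhood
of the image \cite{Ri}, and add a large multiple of $\sum|f_j|^2$. We obtain a function
$\rho_1$ on a neighborhood of $\{\rho\leq1/2\}$ for which $\{\rho_1<1/4\}$ is relatively
compact. If $0<\kappa<1/4$ is a regular value of $\rho_1$, then
\[ D=\{(z,t):\rho_1(z)+2\operatorname{Re}t+|t|^2/\kappa<0\}\subset\C^{N+1} \]
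is strongly pseudoconvex with smooth boundary, and it meets $Y\times\{0\}$ exactly in
$\Omega$. So Theorems \ref{thm:cousin}, \ref{thm:approx} and \ref{thm:dbar}, applied to
the components of $D$, hold for every such $\Omega$.

\end{document}
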